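\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\cE}{\mathcal E}\newcommand{\cR}{\mathcal R}
\newcommand{\cH}{\mathcal H}\newcommand{\cZ}{\mathcal Z}
\newcommand{\cP}{\mathcal P}
\newcommand{\EE}{\mathbb E}\newcommand{\PP}{\mathbb P}\newcommand{\CC}{\mathbb C}
\newcommand{\ddc}{dd^c}
\DeclareMathOperator{\PSH}{PSH}\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\Cov}{Cov}\DeclareMathOperator{\vol}{vol}

\begin{document}
\title{Mostow rigidity for spaces of K\"ahler potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a polarized manifold of dimension at least $2$ is determined by the large-scale geometry of its space of K\"ahler potentials. For $1<p<\infty$, every rough isometry between the finite energy spaces $\cE^p$ of two such manifolds is at bounded distance from a map induced by a biholomorphism or an anti-biholomorphism, up to the Monge--Amp\`ere flip when $p=2$. This fails in dimension $1$. The main step is a rigidity theorem at infinity, valid for all $p\geq1$: the space of geodesic rays, with its radial metric and its cone topology, determines the manifold.
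\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation}
Let $(X,\omega)$ be a connected compact K\"ahler manifold of dimension $n$. With Mabuchi's metric, the space $\cH$ of K\"ahler potentials is formally a symmetric space of non-compact type. Darvas \cite{Dar15,Dar17} identified its completions for the $L^p$ Finsler metrics with the finite energy spaces $(\cE^p,d_p)$. The geometry at infinity is encoded by the space $\cR^p$ of geodesic rays \cite{CC,DL}. Xia \cite{Xia} rebuilt $d_p$ from the order and the rooftop operator $\land$, and showed that $\cR^1$ carries the same kind of structure.

Applications to canonical metrics, through coercivity and geodesic stability, involve these spaces mainly at large scale. For symmetric spaces of finite dimension, the basic large-scale result is Mostow's rigidity theorem \cite{Mos}. In higher rank, its proof extends a coarse map to the boundary, recognizes there an isomorphism of incidence geometries, and concludes that the map is algebraic. We ask the corresponding question in K\"ahler geometry:
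\begin{quote}
Does the metric space $\cE^p$, known only up to a bounded error, determine the complex manifold $X$?
\end{quote}

The closest earlier results concern exact isometries. Lempert \cite{Lem} described the local isometries of $\cH$. Darvas \cite{Dar21} deduced that the global differentiable $L^2$-isometries come from biholomorphisms, anti-biholomorphisms and the \emph{Monge--Amp\`ere flip} $u\mapsto u-2E(u)$, where $E$ is the Monge--Amp\`ere energy. These arguments start from the differential of the map and work in every dimension. A coarse map has no differential, and the answer to our question depends on the dimension.

\subsection{Main results}
We call $(X,\omega)$ \emph{polarized} if $[\omega]$ is a positive real multiple of $c_1(L)$ for an ample line bundle $L$. Let $(X',\omega')$ be a second polarized manifold.

\subsubsection{Rough isometries}
A map $F$ between metric spaces is a \emph{rough isometry} if, for some $K$, its image is $K$-dense and $|d(Fu,Fv)-d(u,v)|\le K$ for all $u,v$.

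Let $f\colon X'\to X$ be biholomorphic or anti-biholomorphic. We write $\pm f^*\omega$ for whichever of the two forms is positive. If $\pm f^*\omega=\omega'+\ddc h$, then $u\mapsto u\circ f+h$ is an isometry for every $d_p$.

\begin{theorem}\label{thm:A}
Let $\dim X\ge2$ and $1<p<\infty$. Let $F\colon\cE^p(X,\omega)\to\cE^p(X',\omega')$ be a rough isometry. After composing $F$ with the flip if necessary, which can only happen for $p=2$, there are a biholomorphism or anti-biholomorphism $f\colon X'\to X$ and a smooth function $h$ with $\pm f^*\omega=\omega'+\ddc h$ such that
\[
\sup_{u\in\cE^p(X,\omega)}d_p(Fu,\,u\circ f+h)<\infty .
\]
\end{theorem}

In particular, in dimension at least $2$ the Gromov--Hausdorff distance between two spaces $(\cH,d_p)$ is $0$ or $\infty$. It is $0$ exactly when the polarized manifolds are isomorphic or conjugate. As in Mostow's theorem, the lowest dimension is flexible.

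\begin{proposition}\label{prop:curves}
Two compact Riemann surfaces of the same genus and the same area have roughly isometric spaces $\cE^p$, for every $p\ge1$.
\end{proposition}

\subsubsection{Rigidity at infinity}
Let $\cR^p(X,\omega)$ be the space of psh geodesic rays in $\cE^p$ emanating from $0$. It carries the \emph{radial metric} $d_p(\ell,k)=\lim_{t\to\infty}d_p(\ell_t,k_t)/t$ and the dilations $a\ell=(\ell_{at})_t$, $a\geq0$. It also carries the \emph{cone topology}, which is $d_p$-convergence for each fixed $t$. For $p=2$ these are the cones over the Tits boundary and over the visual boundary. Following \cite{Lee}, a \emph{boundary isomorphism} is a bijection that preserves these three structures.

\begin{theorem}\label{thm:B}
Let $\dim X\ge2$ and $1\le p<\infty$. If there is a boundary isomorphism $\Phi\colon\cR^p(X,\omega)\to\cR^p(X',\omega')$, then there are a biholomorphism or anti-biholomorphism $f\colon X'\to X$, a constant $c>0$ and a smooth $h$ with $\pm cf^*\omega=\omega'+\ddc h$.

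If $p>1$, and after a possible flip when $p=2$, the ray $\Phi\ell$ is parallel to $(c\,\ell_{t/c}\circ f+h)_t$ for every maximal ray $\ell$.
\end{theorem}

Here the maximal rays \cite{BBJ} are those that come from non-Archimedean metrics. It follows that for $p>1$ they can be recognized inside $\cR^p$ without reference to $X$.

We do not treat transcendental classes, quasi-isometries with a multiplicative constant, or Theorem~\ref{thm:A} for $p=1$.

\subsubsection{Idea of the proof}
We first recover the order of $\cR^p$ from its metric, by testing against rays with many generic logarithmic poles. It follows that $\Phi$ sends each ample divisor $\{s=0\}$ to a current $\omega'+\ddc u_s'$ carried by a pluripolar set. The difficulty is that such a current may have no Lelong numbers at all.

Relations between Monge--Amp\`ere masses show that, for almost every $x\in X'$, the map $s\mapsto\partial u'_s(x)$ sends pencils to lines. When $n\geq 2$, a measurable form of the fundamental theorem of projective geometry makes this map projective for a set of $x$ of positive measure. Its poles force the gradients of the $u_s'$ to be as large as only a divisor can make them.

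\subsection{Structure of the paper}
Section~\ref{sec:pre} contains preliminaries. Section~\ref{sec:bd} constructs the boundary map of a rough isometry. Section~\ref{sec:ord} recovers the order. Section~\ref{sec:div} proves Theorem~\ref{thm:B}. Section~\ref{sec:end} proves Theorem~\ref{thm:A} and Proposition~\ref{prop:curves}.

\subsection{Conventions}
We normalize $\ddc\log|z|=\delta_0$ on $\CC$. Products of currents are non-pluripolar \cite{BEGZ}. We put $V=\int_X\omega^n$ and $\MA(u)=\omega_u^n/V$, and we define $E$ and $d_p$ using $\MA$. We write $u\lor v=\max(u,v)$. The largest $\omega$-psh function below $u$ and $v$ is $u\land v$, which is $-\infty$ if there is none. The words increasing and decreasing are non-strict. Constants $C,\kappa>0$ may change from line to line.

\section{Preliminaries}\label{sec:pre}

\subsection{Masses}
For $u\in\PSH(X,\omega)$ let $m_j(u)=V^{-1}\int_X\omega_u^j\wedge\omega^{n-j}$, and put $m=m_n$, $m(-\infty)=0$. Let $P[u]=\sup_C^*\,(u+C)\land0$. A potential is \emph{model} if $P[u]=u$. We use the following results.
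\begin{enumerate}
\item[(M1)] Mixed masses decrease when the potentials become more singular. If $m(u)>0$, then $P[u]$ is model and has the same mass. If moreover $u\le v$ and $m(u)=m(v)$, then $P[u]=P[v]$. See \cite{WN,DDL18}.
\item[(M2)] The function $m^{1/n}$ is concave on $\PSH(X,\omega)$ \cite{DDL21a}.
\item[(M3)] We have $m(u)+m(v)\le m(u\lor v)+m(u\land v)$ \cite[Section~5]{DDL21b}.
\item[(M4)] If $m(u)\ge\delta>0$, there is $u_0\le u$ with $\omega_{u_0}\ge\kappa(\delta,n)\,\omega$ \cite[Lemma~4.3]{DDL21b}.
\end{enumerate}
For $\psi'\le\psi$, applying (M3) to $\psi\land\chi$ and $\psi'$ gives
\begin{equation}\label{eq:dia}
0\le m(\psi\land\chi)-m(\psi'\land\chi)\le m(\psi)-m(\psi').
\end{equation}

\subsection{Distances}
Along psh geodesics $E$ is affine \cite{Dar15} and $d_1$ is convex \cite{BDL}. Hence
\[
\rho(u,v)=E(v)-E(u\land v)=\tfrac12\bigl(d_1(u,v)+E(v)-E(u)\bigr)
\]
is convex along pairs of geodesics. The function $\tau\mapsto\rho(u+\tau,v)$ is convex, tends to $0$ at $+\infty$, and is asymptotic to $E(v)-E(u)-\tau$ at $-\infty$. So there is a unique probability measure $\sigma_{u,v}$ with
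\[
\rho(u+\tau,v)=\int(s-\tau)_+\,d\sigma_{u,v}(s),
\]
and $\sigma_{v,u}$ is its reflection. For smooth potentials this is the measure of \cite{Ber}. When a base point $u$ is fixed, $\dot v$ denotes the initial velocity of the geodesic $(v_t)_{t\in[0,1]}$ from $u$ to $v$.

\begin{lemma}\label{lem:sigma}
Let $u,v,w\in\cE^p$.
\begin{enumerate}
\item For $y=(u+\tau)\land v$ we have $\sigma_{u,v}((\tau,\infty))\le\MA(y)(\{y<v\})\le\sigma_{u,v}([\tau,\infty))$.
\item We have $d_p(u,v)^p=\int|s|^p\,d\sigma_{u,v}$.
\item If $u\in\cH$, then $\sigma_{u,v}$ is the law of $\dot v$ under $\MA(u)$, and $\|\dot v-\dot w\|_{L^p(\MA(u))}\le d_p(v,w)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) By concavity, $E((u+\tau-h)\land v)-E(y)\le-h\MA(y)(\{y=u+\tau\})$ for $h>0$. Thus $\MA(y)(\{y=u+\tau\})\le\sigma_{u,v}([\tau,\infty))$. Symmetrically, $\MA(y)(\{y=v\})\le\sigma_{u,v}((-\infty,\tau])$. The union of these two contact sets carries $\MA(y)$, and (1) follows.

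(2) Suppose first that $u,v$ have bounded Laplacians. Then so has $y$, and $\{y=u+\tau\}=\{\dot v\ge\tau\}$ \cite{DR}. On this set $\MA(y)=\MA(u)$. By the proof of (1), $\sigma_{u,v}$ is the law of $\dot v$, and (2) is the distance formula of \cite{Dar15}. Applied to $(y,v)$, it gives $\int(s-\tau)_+^p\,d\sigma_{u,v}=d_p(y,v)^p$. Hence $|s|^p$ is uniformly integrable along decreasing smooth approximations, and the general case follows.

(3) The first claim passes to decreasing limits in $v$. By convexity of $\rho$ and concavity of $E$,
\[
\rho(v,w)\ge\frac{\rho(v_t,w_t)}t\ge\int\Bigl(\dot w-\frac{\min(v_t,w_t)-u}{t}\Bigr)\MA(u)\xrightarrow[t\to0]{}\int(\dot w-\dot v)_+\MA(u).
\]
Together with the symmetric bound, this settles $p=1$. For $p>1$, first replace $v$ by $v+\tau$ and integrate against $\tau^{p-2}d\tau$ over $\tau>0$.
\end{proof}

\begin{lemma}\label{lem:between}
Let $p>1$ and $q=\max(p,2)$. Let $(u_s)_{s\in[0,1]}$ be a geodesic of length $D$. If $d_p(u_0,y)\le sD+K$ and $d_p(y,u_1)\le(1-s)D+K$, then $d_p(y,u_s)\le CK^{1/q}(D+K)^{1-1/q}$.
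\end{lemma}
\begin{proof}
Let $w$ be the midpoint of $y$ and $u_s$, and let $\delta=d_p(y,u_s)$. The uniform convexity theorem of \cite{DL} gives
\[
d_p(a,w)^q\le\tfrac12d_p(a,y)^q+\tfrac12d_p(a,u_s)^q-\kappa\delta^q
\]
for all $a$. Taking $a=u_0$ and $a=u_1$, we get $D\le D+2K-\kappa\delta^q(D+K)^{1-q}$.
\end{proof}
Taking $K=o(D)$, we see that midpoints in $\cR^p$ are unique for $p>1$.

\subsection{Rays as random variables}
We recall the Ross--Witt Nystr\"om correspondence \cite{RWN,DX}. A ray $\ell\in\cR^1$ is equivalent to its \emph{test curve}:
\[
\hat\ell_\tau=\inf_{t>0}(\ell_t-t\tau),\qquad \ell_t=\sup_\tau(\hat\ell_\tau+t\tau).
\]
The curves that occur are the concave decreasing families of model potentials, defined for $\tau$ below some $\tau^+$ and equal to $-\infty$ above it, for which $m(\hat\ell_\tau)=\PP(\xi_\ell\ge\tau)$, $\tau<\tau^+$, defines an integrable random variable $\xi_\ell\le\tau^+$. The correspondence preserves the order, and $E(\ell_t)=t\,\EE\xi_\ell$.

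We call the law of $\xi_\ell$ the \emph{law of $\ell$}, and write $\lambda_\ell$ for the decreasing function on $(0,1)$ with this law. By (M2),
\begin{equation}\label{eq:BM}
\PP(\xi_\ell\ge\tau)^{1/n}\text{ is concave for }\tau<\sup\xi_\ell .
\end{equation}
In particular, the only possible atom is at $\sup\xi_\ell$.

We identify $c\in\mathbb R$ with the ray $(ct)_t$, and put $\ell+c=(\ell_t+ct)_t$.

By (M3), the function $(a,b)\mapsto m(\hat\ell_a\land\hat k_b)$ has non-negative increments on rectangles. So
\[
\PP(\xi_\ell\ge a,\ \xi_k\ge b)=m(\hat\ell_a\land\hat k_b)\quad\text{for almost all }(a,b)
\]
defines a \emph{joint law} for each pair of rays. We never use joint laws of triples. The analogous construction for filtrations appears in \cite{BLXZ}.

\begin{lemma}\label{lem:joint}
For $\ell,k\in\cR^p$ we have $d_p(\ell,k)^p=\EE|\xi_\ell-\xi_k|^p$. Moreover, $\ell\le k$ if and only if $\xi_\ell\le\xi_k$ almost surely.
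\end{lemma}
\begin{proof}
By \cite{Xia}, there is a largest ray $\ell\land k$ below $\ell$ and $k$, and $d_1(\ell,k)=d_1(\ell,\ell\land k)+d_1(\ell\land k,k)$. Its test curve is $\hat\ell_\tau\land\hat k_\tau$, which is concave and model. So its law is that of $\min(\xi_\ell,\xi_k)$. This gives the second claim. Applied to $\ell+c$, it shows that $\rho(\ell_t+ct,k_t)/t$ increases to $\EE(\xi_k-\xi_\ell-c)_+$. The first claim now follows from Lemma~\ref{lem:sigma}(2), integrating against $c^{p-2}dc$ when $p>1$.
\end{proof}

Let $\chi$ be concave, increasing and Lipschitz. Reparametrizing $\hat\ell$ by the convex function $\tau\mapsto\inf\{a:\chi(a)\ge\tau\}$ gives a test curve. We denote its ray by $\chi(\ell)$. The joint law of $(\chi(\ell),k)$ is that of $(\chi(\xi_\ell),\xi_k)$.

\section{The boundary map}\label{sec:bd}

\begin{proposition}\label{prop:bd}
Let $p>1$ and $q=\max(p,2)$. A rough isometry $F$ induces a boundary isomorphism $\Phi$ such that, for all $\ell$ and $t$,
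\begin{equation}\label{eq:track}
d_p\bigl(F(\ell_t),(\Phi\ell)_t\bigr)\le C\bigl(1+d_p(0,\ell_t)\bigr)^{1-1/q}.
\end{equation}
\end{proposition}
\begin{proof}
Changing $F$ at one point, we may assume $F(0)=0$. Let $\ell$ have unit speed, and let $(\gamma^j_t)_{t\in[0,2^j]}$ be the geodesic from $0$ to $F(\ell_{2^j})$. By Lemma~\ref{lem:between}, $d_p(F(\ell_t),\gamma_t^j)\le C2^{j(1-1/q)}$ for $t\le2^j$. By convexity of $d_p$ along geodesics \cite{CC,DL},
\[
d_p(\gamma^j_t,\gamma^{j+1}_t)\le Ct\,2^{-j/q}\qquad(t\le2^j).
\]
So the $\gamma^j$ converge to a ray $\Phi\ell$ satisfying \eqref{eq:track}. Extend $\Phi$ by homogeneity.

By \eqref{eq:track}, $\Phi$ preserves the radial metric. For rays of bounded speed and $T\ge t$,
\[
d_p((\Phi\ell)_t,(\Phi k)_t)\le\frac tT\bigl(d_p(\ell_T,k_T)+C(1+T)^{1-1/q}\bigr).
\]
Hence $\Phi$ is continuous for the cone topologies. A coarse inverse of $F$ induces the inverse of $\Phi$.
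\end{proof}

\section{Recovering the order}\label{sec:ord}

In this section the dimensions $n$ of $X$ and $n'$ of $X'$ are arbitrary. On rays, the flip is $\ell\mapsto\ell-2\EE\xi_\ell$.

\begin{theorem}\label{thm:order}
Let $\Phi\colon\cR^p(X,\omega)\to\cR^p(X',\omega')$ be a bijective isometry commuting with dilations.
\begin{enumerate}
\item If $p>1$, then after a possible flip when $p=2$, the map $\Phi$ is an order isomorphism, preserves laws, and commutes with adding constants.
\item If $p=1$, then $\Phi$ is an order isomorphism and preserves the laws of non-negative rays.
\end{enumerate}
\end{theorem}

\subsection{Rays in general position}
Fix functions $g_x\le0$, smooth off $x$ and equal to $\log|z|$ in a chart centred at $x$, with $\ddc g_x\ge-C\omega$ uniformly in $x$. Let $\psi_{x,e}$ be the largest non-positive $\omega$-psh function with Lelong number at least $e$ at $x$. For small $e$ we have $m(\psi_{x,e})\ge m(eg_x)=1-e^n/V$. So \eqref{eq:dia} gives, for every $\psi\le 0$,
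\begin{equation}\label{eq:low}
m(\psi\land\psi_{x,e})\ge m(\psi)-e^n/V .
\end{equation}

\begin{lemma}\label{lem:pole}
For each $\delta>0$ there is $\epsilon>0$ with the following property. If $m(\psi)\ge\delta$, then for almost every $x$ equality holds in \eqref{eq:low} for all $e\le\epsilon$.
\end{lemma}
\begin{proof}
Take $\psi_0\le\psi$ from (M4), and $\epsilon=\epsilon(\delta)$ such that $\psi_0+\epsilon g_x$ is $\omega$-psh. Let $\psi_0(x)>-\infty$. By \eqref{eq:dia}, it suffices to prove $m(w)\le m(\psi_0)-e^n/V$ for
\[
w=(\psi_0\land\psi_{x,e})\lor(\psi_0+eg_x).
\]
For small $r$, the function $w_r=w\lor(\psi_0+e\log r)$ has mass $m(\psi_0)$ and equals $w$ outside the ball $B(x,r)$. So it is enough to show that the mass of $\omega_{w_r}^n$ on $B(x,Rr)$ is at least $e^n-o(1)$, as $r\to0$ and then $R\to\infty$.

Let $g$ be a local potential of $\omega$ vanishing at $x$, and put $W_r(z)=(w_r+g)(rz)-e\log r$. On $B_{2R}$, for small $r$,
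\[
e\log^+|z|+\psi_0(rz)-1\le W_r\le e\log^+|z|+C,
\]
where $C>2-\psi_0(x)$ does not depend on $r$ or $R$. Put $U_r=W_r\lor(e\log^+|z|-C)$. The comparison principle, applied to $U_r$ and $(e-3C/\log R)\log^+|z|+2C$, gives
\[
\int_{B_R}(\ddc U_r)^n\ge(e-3C/\log R)^n.
\]
Upper semicontinuity and the mean value inequality give $\psi_0(r\,\cdot)\to\psi_0(x)$ in $L^1_{\rm loc}$. By the Chern--Levine--Nirenberg inequality, the capacity of $B_R\cap\{\psi_0(r\,\cdot)\le\psi_0(x)-1\}$ tends to $0$. Hence so does its mass for $(\ddc U_r)^n$. On its plurifine open complement we have $U_r=W_r$, and the claim follows.
\end{proof}

We now use up the whole volume with small poles, in the spirit of K\"ahler ball packings \cite{Tru}. Give the square $[0,1]^2\ni(y,r)$ the measure $dy\otimes d(r^n)$. Let $\cZ$ be the set of functions $z(y,r)$ that are step functions of $y$, are continuous, concave and increasing in $r$, and have $z(y,1)$ independent of $y$. Write $\lambda_z$ for the decreasing rearrangement of $z$.

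Let $\alpha$ range over the directed set of pairs $(\mathcal M,\delta)$, where $\mathcal M$ is a finite set of rays and $\delta\to0$. All limits in $\alpha$ are taken along a fixed cofinal ultrafilter.

\begin{proposition}\label{prop:generic}
There are rays $z^\alpha$, for $z\in\cZ$, with laws supported in $[\min z,\max z]$, such that:
\begin{enumerate}
\item the joint law of $(z_1^\alpha,z_2^\alpha)$ converges to that of $(z_1,z_2)$;
\item for every ray $k$, the joint law of $(z^\alpha,k)$ converges to that of $(\lambda_z(s),\lambda_k(1-s))$, with $s$ uniform on $(0,1)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Given $\alpha$, choose $\epsilon$ as in Lemma~\ref{lem:pole} so that $N=V/\epsilon^n$ is an integer larger than $1/\delta$. For points $x_1,\dots,x_N$ and $e\in[0,\epsilon]^N$, put $\psi_e=\bigwedge_i\psi_{x_i,e_i}$ and $|e|=\sum_i e_i^n/V$.

Choose the $x_i$ successively, each time applying Lemma~\ref{lem:pole} to countably many potentials. Together with \eqref{eq:low}, this gives
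\[
\bigl|m(\psi\land\psi_e)-(m(\psi)-|e|)_+\bigr|\le\delta
\]
for $\psi=0$ and for $\psi=\hat k_a$ with $k\in\mathcal M$ and $a\in\mathbb Q$. The estimate holds first for rational $e/\epsilon$, and then for all $e$ by monotonicity.

For $\tau<\max z$ put $e_i(\tau)=\epsilon\inf\{r:z(i/N,r)\ge\tau\}$. These functions are convex and increasing, so $\tau\mapsto\psi_{e(\tau)}$ is a test curve. Let $z^\alpha$ be its ray. We have $|e(\tau)|\to\PP(z<\tau)$, which gives (2). Since $\psi_e\land\psi_{e'}=\psi_{\max(e,e')}$, we also get (1).
\end{proof}

\subsection{The quadratic case}
Write $\Cov(\ell,k)$ for the covariance of $\xi_\ell$ and $\xi_k$. Let $H=L^2(0,1)/\mathbb R$, with covariance as inner product. Put $Qf(s)=f(1-s)$ and $\Gamma(f,g)=\langle f,Qg\rangle$. The rearrangement inequality reads
\[
\Gamma(\lambda_\ell,\lambda_k)\le\Cov(\ell,k)\le\langle\lambda_\ell,\lambda_k\rangle .
\]
Equality on the right holds only if the joint law is that of $(\lambda_\ell,\lambda_k)$.

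\begin{proposition}\label{prop:quad}
Let $p\ge2$. A bijection $\Phi\colon\cR^p(X,\omega)\to\cR^p(X',\omega')$ that preserves means and covariances preserves joint laws.
\end{proposition}
\begin{proof}
\textbf{Step 1}. We show that for fixed $z$ the laws of $\Phi z^\alpha$ have uniformly bounded supports.

Put $J(\ell)=\sup\xi_\ell-\EE\xi_\ell$ and $A(\ell)=\EE|\xi_\ell-\EE\xi_\ell|$. By \eqref{eq:BM} and Markov's inequality, $A/2\le J\le CA$. Also $\Cov(\ell,k)\ge-J(\ell)J(k)$.

For the function $r\in\cZ$ we have $-\Gamma(\lambda_r,\lambda_k)\ge\kappa A(k)$, as one checks by writing $\lambda_k$ as a superposition of the functions $1_{(0,s)}$. The variances of $\Phi r^\alpha$ are bounded, hence so are the numbers $J(\Phi r^\alpha)$. Therefore
\[
\kappa A(k)\le-\lim_\alpha\Cov(\Phi r^\alpha,\Phi k)\le CJ(\Phi k).
\]
Suppose now that $|\xi_\ell-\EE\xi_\ell|\le B$. Then $\Cov(\Phi\ell,k')\le BA(\Phi^{-1}k')\le CBJ(k')$ for every $k'$. Let $\xi=\xi_{\Phi\ell}-\EE\xi_{\Phi\ell}$. For $\tau<0$, take for $k'$ the function of $\Phi\ell$ given by $-(\tau-\xi)_+$. We obtain
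\[
-\tau\,\EE(\tau-\xi)_+\le CB\,\EE(\tau-\xi)_+,
\]
so $\xi\ge-CB$. The upper bound follows from $J\le CA$.

\textbf{Step 2}. We construct a unitary operator.

By Step 1, $\theta z=\lim_\alpha\lambda_{\Phi z^\alpha}$ exists in $H$ and has the norm of $\lambda_z$. Define $\cZ'$ and $\theta'$ in the same way from $X'$ and $\Phi^{-1}$. Proposition~\ref{prop:generic}(2) gives
\begin{equation}\label{eq:gamma}
\Gamma(\lambda_z,\lambda_k)\ge\Gamma(\theta z,\lambda_{\Phi k})\qquad\text{for all }k.
\end{equation}
Take $k=\Phi^{-1}z'^{\alpha}$ and pass to the limit. With the symmetric inequality, we get
\begin{equation}\label{eq:dual}
\Gamma(\lambda_z,\theta'z')=\Gamma(\theta z,\lambda_{z'}).
\end{equation}
The $\lambda_{z'}$ span a dense subspace of $H$. So every linear relation among the $\lambda_z$ also holds among the $\theta z$.

The functions $\lambda_{\chi(r)}=\chi\circ\lambda_r$, with $\chi$ concave and increasing, form a convex cone with dense span. On this cone $\lambda_z\mapsto\theta z$ is additive and preserves norms. It therefore extends to a linear isometry $\Theta$ of $H$. By \eqref{eq:dual}, $\theta z=\Theta\lambda_z$ for all $z\in\cZ$. Likewise we get $\Theta'$, and $\Theta^*=Q\Theta'Q$. Thus $\Theta$ is unitary. We extend it to $L^2(0,1)=\mathbb R\oplus H$ by $\Theta1=1$.

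\textbf{Step 3}. A Markov operator is a positive operator on $L^2(0,1)$ that preserves constants and integrals. Equivalently, it is a coupling of two uniform variables. We show that $\Theta T\Theta^{-1}$ is Markov whenever $T$ is.

Let $z_1,z_2\in\cZ$ have non-atomic laws, and let $T$ be the coupling of their ranks. The functions $\theta\chi(z_i)$ are decreasing and have dense span, so there is no interval on which all of them are constant. Replacing $z_i$ by a suitable countable sum of functions $\chi(z_i)$, we may assume that $\theta z_i$ is strictly decreasing. This does not change $T$.

Let $\psi^\alpha_{i,s}$ be the value of the test curve of $\Phi z_i^\alpha$ at $\tau=\theta z_i(s)$. Its mass tends to $s$. The limit $\lim_\alpha m(\psi^\alpha_{1,s}\land\psi^\alpha_{2,t})$ is the distribution function of a coupling $T'$.

The covariance of $\Phi z_i^\alpha$ and $\Phi(\chi(z_i)^\alpha)$ tends to $\langle\theta z_i,\theta\chi(z_i)\rangle$, so their limiting joint law is monotone. Let $\varphi^\alpha$ be the value of the test curve of $\Phi(\chi(z_i)^\alpha)$ at a generic level, with limiting mass $s\in(0,1)$. Then $m(\varphi^\alpha\land\psi^\alpha_{i,s})\to s$. By \eqref{eq:dia}, we may replace $\varphi^\alpha$ by $\psi^\alpha_{i,s}$ when computing limiting joint laws. Consequently
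\[
\langle\lambda_{\chi_1(z_1)},T\lambda_{\chi_2(z_2)}\rangle=\Cov(\chi_1(z_1),\chi_2(z_2))=\langle\theta\chi_1(z_1),T'\theta\chi_2(z_2)\rangle .
\]
This says that $T'=\Theta T\Theta^{-1}$.

For a permutation $\pi$ of $\{1,\dots,N\}$, let $z_\pi=-M^{\pi(i)}(1-r)$ when $y$ is in the $i$-th of $N$ equal intervals. As $M\to\infty$, the operator $T$ of the pair $(z_{\rm id},z_\pi)$ tends weakly to the corresponding permutation of intervals. These permutations are weakly dense in the weakly closed set of Markov operators \cite{Bro}. This completes Step 3.

\textbf{Step 4}. We show that $\Theta$ is the identity.

Apply Step 3 to the projection onto the span of $1$ and $1_S$. The range of a Markov projection is a lattice, so $\Theta1_S$ takes only two values.

Let $S_1,S_2,S_3$ be a partition into sets of positive measure. The functions $\Theta1_{S_1}$, $\Theta1_{S_2}$ and their sum are two-valued, and the first two are linearly independent in $H$. This forces $\Theta1_{S_i}=a_i+b1_{S_i'}$ for a partition $(S'_i)$ and a common $b\neq0$. Comparing covariances gives $|S_i||S_j|=b^2|S'_i||S'_j|$ for $i\ne j$. Hence $b=\pm1$ and $|S'_i|=|S_i|$.

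If $|S|<1/2$, the sign $b$ is determined by $S$, and it is the same for disjoint sets. So $b$ is a global constant, and $b\Theta$ preserves the laws of functions of mean zero.

If $b=-1$, then for $z=\min(r,1/2)$ the law of $\theta z$ has an atom at its infimum. This contradicts \eqref{eq:BM}, which passes to limits. So $b=1$. As $\theta z$ is decreasing, $\theta z=\lambda_z$.

\textbf{Step 5}. By \eqref{eq:gamma} and its symmetric version, $\Gamma(g,\lambda_k)=\Gamma(g,\lambda_{\Phi k})$ for $g(s)=\chi((1-s)^{1/\max(n,n')})$, since these $g$ arise from both $\cZ$ and $\cZ'$. They have dense span, so $\Phi$ preserves laws.

Now $\Phi\ell$ and $\Phi\chi(\ell)$ have the largest possible covariance. Their joint law is therefore that of $(\xi_\ell,\chi(\xi_\ell))$, and Lemma~\ref{lem:joint} gives $\Phi\chi(\ell)=\chi(\Phi\ell)$. Thus $\Phi$ preserves all the numbers $\EE[\chi_1(\xi_\ell)\chi_2(\xi_k)]$, and these determine the joint law.
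\end{proof}

\subsection{Rays of potentials}
For $u\in\PSH(X,\omega)$, let $\ell^u$ be the ray whose test curve is $0$ for $\tau\le0$, is $P[\tau u]$ for $0<\tau<1$, and is $-\infty$ for $\tau>1$. Then
\begin{equation}\label{eq:mass}
\PP(\xi_{\ell^u}\ge\tau)=\sum_{j=0}^n\binom nj\tau^j(1-\tau)^{n-j}m_j(u),\qquad0<\tau<1 .
\end{equation}
The least upper bound of $\ell^u$ and $\ell^v$ is $\ell^{u\lor v}$.

For a non-zero section $s$ of a power of $L$, let $u_s$ be the potential with $\sup u_s=0$ whose current $\omega_{u_s}$ is a multiple of $[s=0]$. The right side of \eqref{eq:mass} is then $(1-\tau)^n$.

\subsection{Proof of Theorem~\ref{thm:order}}
Put $\phi_p(x)=|x|^{p-1}\operatorname{sgn}x$. For $\ell$ of unit speed, Lemma~\ref{lem:joint} gives
\[
\beta(\ell,k):=\lim_{t\to\infty}\bigl(d_p(t\ell,k)-t\bigr)\ge-\EE[\phi_p(\xi_\ell)\xi_k],
\]
with equality unless $p=1$ and $\PP(\xi_\ell=0)>0$. Since $\Phi$ is an isometry, $\beta(\Phi(1),k)+\beta(\Phi(-1),k)=0$ for all $k$.

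Take $k=z^\alpha$ on $X'$, with $z=r-\EE r$. By Proposition~\ref{prop:generic}(2), both terms have non-negative limits, and the limit is positive unless $\phi_p(\xi_{\Phi(\pm1)})$ is constant. So $\phi_p(\xi_{\Phi(\pm1)})$ is constant.

\emph{The case $p>1$.} We get $\Phi(c)=\varepsilon c$ for all $c\in\mathbb R$, with $\varepsilon=\pm1$. The ray $\frac12(\ell+c)$ is the unique midpoint of $\ell$ and $c$, so $\Phi(\ell+c)=\Phi\ell+\varepsilon c$. Put $\eta=\xi_k-\xi_\ell$ and $\eta'=\varepsilon(\xi_{\Phi k}-\xi_{\Phi\ell})$. Then
\[
\EE|\eta-c|^p=\EE|\eta'-c|^p\qquad\text{for all }c.
\]

If $p$ is not an even integer, $\eta$ and $\eta'$ have the same law, because the Fourier transform of $|x|^p$ has no zero away from the origin (compare \cite{Rud}). There are non-constant rays whose law has an atom, so \eqref{eq:BM} excludes $\varepsilon=-1$. We conclude by Lemma~\ref{lem:joint}.

If $p$ is even, $\eta$ and $\eta'$ have the same moments up to order $p$. Proposition~\ref{prop:quad} then applies to $\Phi$ if $\varepsilon=1$, and to its flip if $\varepsilon=-1$. If $\varepsilon=-1$ and $p\ge4$, the third central moment of every law would be both preserved and reversed, hence zero. This is false for $\min(\ell^{u_s},\tau)$ with $\tau>0$ small.

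\emph{The case $p=1$.} Here $\xi_{\Phi(1)}$ has constant sign, so $\Phi$ multiplies all means by a fixed $\varepsilon=\pm1$. We have $\ell\le k$ exactly when $d_1(\ell,k)=\EE\xi_k-\EE\xi_\ell$. So $\Phi$ preserves or reverses the order.

The non-negative rays of mean $1$ have least upper bound $n+1$. Indeed, this is an upper bound by \eqref{eq:BM}, and the rays $(n+1)\ell^{u_s}$ show that it is the least one.

The non-positive rays of mean $-1$ have no lower bound in $\cR^1$. Indeed, comparison with multiples of $\min(\ell^{u_s}-\tau,0)$ shows that such a bound would satisfy $\PP(\xi\le-\kappa/\tau)\ge\kappa\tau$ for all small $\tau$.

Hence $\varepsilon=1$ and $\Phi(n+1)=n'+1$. Comparing means, $\Phi(c)=c$ for $c>0$. So $\Phi$ preserves $\EE|\xi_\ell-c|$ for $c\geq0$, which determines the law of a ray $\ell\ge0$. \qed

\section{Recovering the divisors}\label{sec:div}

In this section $n\geq2$, and $\Phi$ is a boundary isomorphism normalized as in Theorem~\ref{thm:order}.

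\subsection{Polar potentials}
For $u\in\PSH(X,\omega)$, the current $N(u)=1_{\{u=-\infty\}}\omega_u$ is closed and positive, of mass $V(1-m_1(u))$. We call $u$ \emph{polar} if $m_1(u)=0$. Currents of this kind are studied in \cite{McC}, and their rays appear in \cite{DGS}. Let $\cP$ be the set of polar potentials with $\sup u=0$, in the $L^1$ topology.

\begin{lemma}\label{lem:N}
If $u\le v+C$, or if $\ell^u\le\ell^v$, then $N(u)\ge N(v)$.
\end{lemma}
\begin{proof}
A bounded difference of $\omega$-psh functions lies in $W^{1,2}$, so its $\ddc$ does not charge polar sets. If $u\le v+C$, we get $\omega_{u\lor(v-j)}\ge N(v)$, and we let $j\to\infty$. If $\ell^u\le\ell^v$, then $\ell^{u\lor v}=\ell^v$, so $m_1(u\lor v)=m_1(v)$ by \eqref{eq:mass}. By the first case, $N(v)=N(u\lor v)\le N(u)$.
\end{proof}

\begin{lemma}\label{lem:polar}
The map $u\mapsto\ell^u$ is a homeomorphism from $\cP$ onto the set of rays with $\PP(\xi_\ell\ge\tau)=(1-\tau)^n$ for $\tau\in[0,1]$, in the cone topology.
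\end{lemma}
\begin{proof}
If $u$ is polar, then $m_j(u)=0$ for all $j\ge1$ by (M1), so $\ell^u$ has this law. Injectivity follows from Lemma~\ref{lem:N}.

Conversely, let $\ell$ have this law and put $u=\lim_{\tau\uparrow1}\hat\ell_\tau$. Then $\sup u=0$, and $\tau u\le\hat\ell_\tau$ by concavity. By \eqref{eq:mass} and (M1), $u$ is polar and $\ell=\ell^u$.

Suppose $\ell^{u_j}\to\ell^u$, and let $v$ be a limit point of $(u_j)$. From $\ell_t^{u_j}\ge(u_j+t)\lor0$ we get $\ell^v\le\ell^u$. Hence $N(v)\ge\omega_u$, so $v=u$.

Suppose $u_j\to u$. By Lemma~\ref{lem:N}, the current of $P[\tau u_j]$ dominates $\tau\omega_{u_j}$. So every limit point of $P[\tau u_j]$ lies below $P[\tau u]$. For each $M$ we have
\[
\ell_t^{u_j}\le\max_{0\le i<M}\bigl(P[iu_j/M]+t(i+1)/M\bigr).
\]
Thus every $L^1$ limit point $w$ of $\ell^{u_j}_t$ satisfies $w\le\ell_t^u$. All these rays have the same energy and $E$ is upper semicontinuous, so $w=\ell_t^u$. Convergence in $L^1$ together with convergence of $E$ is $d_1$-convergence \cite{Dar15}. For uniformly bounded potentials, this implies $d_p$-convergence.
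\end{proof}

\begin{proposition}\label{prop:transport}
We have $n'=n$, and there is a homeomorphism $u\mapsto u'$ from $\cP$ to $\cP'$ with $\Phi\ell^u=\ell^{u'}$. Moreover:
\begin{enumerate}
\item $m_j(u_1\lor\dots\lor u_r)=m_j(u'_1\lor\dots\lor u'_r)$ for all $j$ and $r$;
\item if $a>0$ and $a\omega_v\le\omega_u$, then $a\omega'_{v'}\le\omega'_{u'}$.
\end{enumerate}
\end{proposition}
\begin{proof}
By \eqref{eq:BM} for $\Phi\ell^{u_s}$, the function $(1-\tau)^{n/n'}$ is concave. So $n\le n'$, and $n=n'$ by symmetry. Lemma~\ref{lem:polar} gives the homeomorphism. Part (1) follows from \eqref{eq:mass}, because $\Phi$ preserves least upper bounds.

In (2) we have $u\le av+C$, so $\ell^u\le a^{-1}\ell^v$. Hence $\ell^{u'}\le a^{-1}\ell^{v'}$, which means $\ell^{u'}\le\ell^{av'}$. Now apply Lemma~\ref{lem:N}.
\end{proof}

\subsection{Gradients}
\begin{lemma}\label{lem:grad}
Let $u_0,u_1,u_2\in\cP$. Then $m_2(u_0\lor u_1\lor u_2)=0$ if and only if $\partial(u_1-u_0)\wedge\partial(u_2-u_0)=0$ almost everywhere.
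\end{lemma}
\begin{proof}
We may replace the maximum by $v=\log\sum e^{u_i}$. In a chart, let $g$ be a potential of $\omega$. Put $a_i=(u_i+g+k)\lor0$, $w=\log\sum e^{a_i}$ and $t_i=e^{a_i-w}$. If the $a_i$ were smooth, we would have
\[
\ddc w=\sum t_i\,\ddc a_i+\gamma,\qquad\gamma=\sum_{i<j}t_it_j\,d(a_i-a_j)\wedge d^c(a_i-a_j),
\]
and therefore
\begin{equation}\label{eq:sand}
\gamma^2\le(\ddc w)^2\le\gamma^2+2\sum\ddc a_i\wedge\ddc w .
\end{equation}

Let $a_i^\epsilon$ be the usual regularizations, and put $b=a_i^\epsilon-a_i^\delta$. Up to a constant, the measure $|\partial b\wedge\partial a_j^\eta|^2\omega^n$ is at most
\[
db\wedge d^cb\wedge\ddc\bigl((a_j^\eta)^2\bigr)\wedge\omega^{n-2}.
\]
This tends to $0$ as $\epsilon,\delta,\eta\to0$, by the Bedford--Taylor convergence theorem. So $\partial a_i^\epsilon\wedge\partial a_j^\epsilon$ converges in $L^2_{\rm loc}$. Hence \eqref{eq:sand} holds for the $a_i$ themselves, with $\gamma^2$ computed pointwise.

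On the plurifine open set $\{\min a_i>0\}$, the last term of \eqref{eq:sand} vanishes, since $\int\omega_{u_i}\wedge\omega_v\wedge\omega^{n-2}\le Vm_1(u_i)=0$. Let $k\to\infty$. We find that $\omega_v^2\wedge\omega^{n-2}$ is absolutely continuous, with density a positive function times $|\partial(u_1-u_0)\wedge\partial(u_2-u_0)|^2$.
\end{proof}

\begin{lemma}\label{lem:weak}
The quantity $R^2\vol\{|\partial u|>R\}$ is bounded uniformly in $R\ge1$ and $u\in\PSH(X,\omega)$. It tends to $0$ as $R\to\infty$ if $\omega_u$ charges no divisor.
\end{lemma}
\begin{proof}
Normalize $\sup u=0$. It suffices to treat one partial derivative of a negative psh function $u(z,w)$ on a polydisc, with $z\in\CC$. Put $M(w)=\|u(\cdot,w)\|_{L^1}$. Then $M$ is bounded in $L^2$, uniformly in $u$. On a smaller disc,
\[
|\partial_zu|\le C|z|^{-1}*\mu_w+CM(w),
\]
where $\mu_w$ is the Riesz measure of $u(\cdot,w)$ on an intermediate disc, and $\|\mu_w\|\le CM(w)$. The weak type inequality $\operatorname{area}\{|z|^{-1}*\mu>R\}\le C\|\mu\|^2/R^2$ gives the first claim.

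If $\mu$ has no atoms, then $R^2\operatorname{area}\{|z|^{-1}*\mu>R\}\to0$. To see this, cover the disc by small discs $D_i$ whose doubles have bounded overlap. The upper limit is at most $C\sum\mu(2D_i)^2$, which is arbitrarily small.

Suppose $\omega_u$ charges no divisor. By Siu's theorem, almost every disc misses the points with positive Lelong number. By Skoda's and Fubini's theorems, on almost every disc $e^{-ju}$ is locally integrable for all $j$. So $\mu_w$ has no atoms for almost every $w$, and dominated convergence applies.
\end{proof}

\subsection{Measurable projective geometry}
Without measurability, Step 1 below fails, because of the colourings defined by valuations \cite{HS}.

\begin{lemma}\label{lem:ftpg}
Let $W$ be a complex vector space of finite dimension at least $3$, and let $G\colon\PP(W)\to\CC^n$ be measurable. Assume that, up to null sets, $G$ maps almost every line into a complex affine line, but does not map $\PP(W)$ into one. Then $G(s)=A(s)/\pi(s)$ almost everywhere, for a linear or antilinear map $(A,\pi)\colon W\to\CC^n\times\CC$.
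\end{lemma}
\begin{proof}
We ignore null sets throughout. A line \emph{meets} a set if it does so in positive measure.

\textbf{Step 1}. We show that the preimage of any line $\Lambda$ is null.

Suppose not. If $G$ is not constant on $G^{-1}(\Lambda)$, partition $\CC^n$ into two pieces of $\Lambda$ and the complement of $\Lambda$. If $G$ has the constant value $o$ there, partition $\CC^n$ into $\{o\}$ and two unions of punctured lines through $o$. In both cases we can pull back to a partition $\Omega_0,\Omega_1,\Omega_2$ into sets of positive measure, such that almost no line meets all three. We may restrict it to a plane.

Choose two generic points of $\Omega_0$ as the directions of affine coordinates $(x,y)$. Almost every coordinate line meets $\Omega_0$, hence at most one of $\Omega_1,\Omega_2$. So there are $S,S'\subset\CC$ with
\[
\Omega_1\subset S\times S',\qquad\Omega_2\subset S^c\times S'^c.
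\]
A line that meets $\Omega_1$ and $\Omega_2$ avoids $\Omega_0$. It is therefore the graph of an affine map sending $S$ onto $S'$. Such lines form a set of positive measure. Thus the stabilizer of $S$ in the affine group has positive measure, and is the whole group. This is absurd, as neither $S$ nor $S^c$ is null.

\textbf{Step 2}. We treat a generic plane in $\PP(W)$.

Take a generic line of the plane as line at infinity, and two generic points $a,b$ on it as directions of the coordinates $(x,y)$. Let $\Lambda$ be the line through $G(a)\ne G(b)$. The plane spanned by $\Lambda$ and $G(x,y)$ depends on neither $x$ nor $y$. In its projective closure, send $\Lambda$ to infinity and use $G(a),G(b)$ as coordinate directions.

Then $G=(G_1(x),G_2(y))$ with $G_1,G_2$ non-constant. For almost every $t$, there is $t'\ne0$ such that $G_1(x)+t'G_2(y)$ is a function of $x+ty$. This is Pexider's form of Cauchy's equation. Its measurable solutions are real affine, and their linear parts satisfy $L_1(ty)=t'L_2(y)$. As $t$ varies, this forces $L_1,L_2$ to be both complex linear or both antilinear. So the lemma holds on the plane, with $(A,\pi)$ injective.

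\textbf{Step 3}. Fix a generic $s_0\in W$. On almost every $2$-dimensional subspace through $s_0$, Step 2 gives a unique pair $(A,\pi)$ with $\pi(s_0)=1$. These pairs define a measurable map on $W$. It is linear or antilinear on almost every $3$-dimensional subspace through $s_0$. So it is additive almost everywhere, hence real linear, and then linear or antilinear.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:B}}
Let $W=H^0(X,kL)$ with $kL$ very ample. For $s\in\PP(W)$, put $u'_s=(u_s)'$ and $T_s=\omega'_{u_s'}$. The map $s\mapsto\partial u'_s$ is continuous with values in $L^1$. So there is a jointly measurable version
\[
G_x(s)=\partial u_s'(x)\in T_x^*X' .
\]

\textbf{Step 1}. We show that $T_s$ charges a divisor for a set of $s$ of positive measure.

The form $d\log(s_1/s_0)\wedge d\log(s_2/s_0)$ vanishes for three sections in a pencil. Since $n\ge2$, it does not vanish identically for a general triple. Apply Lemma~\ref{lem:grad} on $X$ and on $X'$, Proposition~\ref{prop:transport}(1), and Fubini's theorem. We find that for almost every $x$, the map $G_x$ sends almost every line into a line. For $x$ in a set $\Omega$ of positive measure, it does not send $\PP(W)$ into a line.

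By Lemma~\ref{lem:ftpg}, $G_x=A_x/\pi_x$ for $x\in\Omega$. Shrinking $\Omega$, and replacing $X$ by its conjugate if necessary, we may assume that $(A_x,\pi_x)$ is linear.

The map $G_x$ is not constant, so it has a pole along a hyperplane. Hence $\liminf_{R\to\infty}R^2\vol\{s:|G_x(s)|>R\}>0$. By Fatou's lemma and Fubini's theorem,
\[
\liminf_{R\to\infty}\int_{\PP(W)}R^2\vol\{x:|\partial u'_s(x)|>R\}\,ds>0 .
\]
The claim now follows from Lemma~\ref{lem:weak} and dominated convergence.

\textbf{Step 2}. Suppose that $\{s=0\}$ is a prime divisor and that $T_s$ charges a prime divisor $D$. We show that $T_s$ is a multiple of $[D]$.

Let $t$ be any section of a power of $L'$ that vanishes on $D$. Write $u_t=w'$ with $w\in\cP$. Then $m_1(u_s\lor w)=m_1(u'_s\lor u_t)<1$. So $N(u_s\lor w)$ is a non-zero closed positive current dominated by both $\omega_{u_s}$ and $\omega_w$. It must equal $a\omega_{u_s}$ for some $a>0$.

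By Proposition~\ref{prop:transport}(2), $T_s$ is supported on $\{t=0\}$. Varying $t$, we see that $T_s$ is supported on $D$, as required.

By Bertini's theorem, the set $S$ of those $s$ for which $T_s$ is a multiple of a prime divisor has positive measure.

\textbf{Step 3}. We construct a meromorphic map.

View $S$ as a cone in $W$. Choose a generic density point $s_0\in S$. Complete it to a basis by small generic vectors $s_i\in S$ with $s_0+s_i\in S$. Subtract $G_x(s_0)$ from $G_x$, and normalize $\pi_x(s_0)=1$.

For $s\in S$, the form $x\mapsto G_x(s)=\partial(u_s'-u'_{s_0})(x)$ is now meromorphic. On $\Omega$ we have
\[
\pi_x(s_i)\bigl(G_x(s_i)-G_x(s_0+s_i)\bigr)=G_x(s_0+s_i)\ne0,\qquad A_x(s_i)=\pi_x(s_i)G_x(s_i).
\]
So on $\Omega$, the maps $\pi$ and $A$ agree with meromorphic ones, which we denote by the same letters.

For almost every $s\in S$, the meromorphic identity $\pi(s)G(s)=A(s)$ holds on $\Omega$, hence on $X'$. Also, $(A_x,\pi_x)$ has rank at least $3$ for general $x$. Therefore Lemma~\ref{lem:ftpg} applies to $G_x$ for almost every $x\in X'$. It shows that $G_x$ is real analytic off a hyperplane, so the identity extends from $S$ to almost every $s\in\PP(W)$.

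Regard $\pi$ as a map $X'\dashrightarrow\PP(W^*)$, and let $D_s$ be the pull-back of the hyperplane defined by $s$. By the identity, for almost every $s$ the current $T_s$ is supported on the union of $D_s$ and a fixed divisor. By Step 2 and the injectivity of $s\mapsto T_s$, it is a multiple of a moving component of $D_s$.

If the image of $\pi$ were a curve, the functions $u'_s-u'_t$ would be pulled back from the curve of the Stein factorization. Then $G_x$ would take its values in a line, which is false. So the general $D_s$ is prime, by Bertini's theorem.

Thus $T_s=a[D_s]$ for almost every $s$, where $a>0$ is determined by the cohomology classes. By continuity, this holds for all $s$.

\textbf{Step 4}. We show that $\pi$ is an isomorphism onto $X$.

Sections $s_1,\dots,s_r$ have no common zero on $X$ exactly when $m(\bigvee u_{s_i})=1$. By Proposition~\ref{prop:transport}(1), this happens exactly when the $D_{s_i}$ have no common point. Hence $\pi$ is a morphism, and its image is $X\subset\PP(W^*)$.

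Undoing the conjugation, we have a holomorphic or antiholomorphic surjection $f\colon X'\to X$, and $T_s=\pm cf^*\omega_{u_s}$ for some $c>0$. Since $u_{s^j}=u_s$, and since the sets $f^{-1}\{s=0\}$ determine $f$, neither $f$ nor $c$ depends on $k$.

We may take for $L'$ the ample bundle obtained by pulling back $L$, conjugated if $f$ is antiholomorphic. The same argument for $\Phi^{-1}$ then gives a surjection $f'\colon X\to X'$, and $f\circ f'$ preserves every divisor $\{s=0\}$. So $f\circ f'$ is the identity, and $f$ is bijective.

\textbf{Step 5}. Let $p>1$. Both $\Phi$ and the map in the statement are isometric order isomorphisms. Both commute with dilations and with adding constants, and they agree on the rays $\ell^{u_s}$. So they agree on finite least upper bounds of rays $a\ell^{u_s}+b$.

These include the rays of all ample test configurations, each of which is the least ray above a subgeodesic $\max_i(u_{s_i}+\lambda_it)$. A maximal ray is a decreasing $d_1$-limit of such rays \cite{BBJ,DX}. If it lies in $\cR^p$, it is also their $d_p$-limit, by Lemma~\ref{lem:joint}. \qed

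\section{Rough isometries}\label{sec:end}

\subsection{Busemann functions}
Let $p>1$. For a ray $\ell$ of unit speed, put $b_\ell(v)=\lim_{T\to\infty}(d_p(v,\ell_T)-T)$. For $u\in\cH$, let $\zeta_u$ be the initial velocity of the ray from $u$ parallel to $\ell$.

\begin{lemma}\label{lem:buse}
For $u,v\in\cH$,
\begin{equation}\label{eq:sub}
b_\ell(v)-b_\ell(u)\ge-\int\phi_p(\zeta_u)\,\dot v\,\MA(u).
\end{equation}
If $d_p(w_T,\ell_T)=o(T)$, then $d_p(v,w_T)-d_p(0,w_T)\to b_\ell(v)$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:sigma}(3), at the base point $u$ we have $\dot w_T/T\to\zeta_u$ in $L^p$, and
\[
d_p(v,w_T)-d_p(u,w_T)\ge\|\dot w_T-\dot v\|_p-\|\dot w_T\|_p .
\]
So any pointwise cluster point $b$ of the functions $d_p(\cdot,w_T)-d_p(0,w_T)$ is Lipschitz and satisfies \eqref{eq:sub}. This applies in particular to $b_\ell$.

Let $v=u+t\eta$ with $\eta$ smooth. Then $\dot v\le t\eta$ and $|\dot v|\le C|t|$, while
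\[
\int\dot v\,\MA(u)=E(v)-E(u)=t\int\eta\,\MA(u)+O(t^2).
\]
Thus $\dot v=t\eta+o(t)$ in $L^p$. Consequently the derivative of $b$ along a line segment in $\cH$ is $-\int\phi_p(\zeta_u)\eta\,\MA(u)$ wherever it exists. It follows that $b=b_\ell$.
\end{proof}

\begin{lemma}\label{lem:sep}
For $u,v\in\cH$ we have $d_p(u,v)\le C\sup_\ell|b_\ell(u)-b_\ell(v)|$. Here $\ell$ runs over the maximal rays of unit speed, and $C=C(n,p)$.
\end{lemma}
\begin{proof}
By symmetry, it suffices to bound $\|\dot v_+\|_p$ at the base point $u$. The function $\dot v$ is continuous. By Vitali's covering theorem, there are finitely many disjoint coordinate balls $B_i$, of radii $r_i$, and numbers $a_i>0$, such that:
\begin{itemize}
\item on $B_i$, the form $\omega_u$ is within a factor $2$ of the Euclidean form, and $\dot v\ge a_i$;
\item $\sum a_i^p\MA(u)(B_i)\ge\frac12\|\dot v_+\|_p^p$.
\end{itemize}
Put $e_i=\kappa r_i^2$ with $\kappa=\kappa(n)$ small. There is an $\omega_u$-psh function $g_i\le0$, supported in $B_i$, whose only singularity is a logarithmic pole of weight $e_i$ at the centre $x_i$.

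Let $k$ be the ray with test curve $\bigwedge_i\psi_{x_i,\,e_i(1+\tau/a_i)_+}$ for $\tau<0$. This test curve is defined by conditions on Lelong numbers, so $k$ is maximal \cite{DX}. We have $\PP(\xi_k<\tau)=V^{-1}\sum e_i^n(1+\tau/a_i)_+^n$. Hence $d_p(0,k)\ge\kappa\|\dot v_+\|_p$.

The parallel ray from $u$ lies below $u$. It lies above $u+\sum(1+\tau/a_i)_+g_i+t\tau$ for each $\tau<0$. So its initial velocity $\zeta$ vanishes off the balls, and $-a_i\le\zeta\le0$ on $B_i$. In particular $\dot v\ge|\zeta|$ wherever $\zeta\neq0$. For $\ell=k/d_p(0,k)$, inequality \eqref{eq:sub} gives $b_\ell(v)-b_\ell(u)\ge d_p(0,k)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:A}}
Apply Proposition~\ref{prop:bd} and Theorem~\ref{thm:B}. After a flip if necessary, and after composing with an isometry induced by $f$, we may assume that $X'=X$, that $\omega'=c\omega$, and that $(\Phi\ell)_t=c\,\ell_{t/c}$ for all maximal $\ell$.

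\textbf{Step 1}. We show that $c=1$.

Let $\ell,k$ be maximal rays of speed at most $1$, and put $a(t)=d_p(\ell_t,k_t)/t$. By \eqref{eq:track}, $|a(t)-a(t/c)|\le Ct^{-1/q}$ for $t\ge1$. If $c\ne1$, summing a geometric series gives
\[
d_p(\ell,k)\le d_p(\ell_t,k_t)/t+Ct^{-1/q},
\]
with $C$ independent of $\ell$ and $k$. So for these rays, convergence in the cone topology implies convergence in the radial metric.

Now let $s_j\to s$ be sections defining distinct prime divisors. By Lemma~\ref{lem:polar}, $\ell^{u_{s_j}}\to\ell^{u_s}$ in the cone topology. But the joint law of these two rays is given by $(1-a-b)_+^n$ for $a,b\geq0$. So their radial distance is a positive constant, a contradiction.

\textbf{Step 2}. After a bounded change of $F$, we may assume that $F(0)=0$ and $F(\cH)\subset\cH$. Let $\ell$ be maximal of unit speed, and put $w_T=F(\ell_T)$. By \eqref{eq:track} and Lemma~\ref{lem:buse},
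\[
|b_\ell(Fu)-b_\ell(u)|\le2K\qquad(u\in\cH).
\]
Lemma~\ref{lem:sep} gives $d_p(Fu,u)\le CK$ on $\cH$. Since $\cH$ is dense in $\cE^p$, the theorem follows. \qed

\subsection{Proof of Proposition~\ref{prop:curves}}
Identify the two surfaces by a diffeomorphism. For $u\in\PSH(X,\omega)$, define $Fu\in\PSH(X',\omega')$ by the equality of measures $\omega'_{Fu}=\omega_u$ and the normalization $\int Fu\,\omega'=\int u\,\omega$.

Both Green functions are $\log\operatorname{dist}+O(1)$. So $|Fu-u|\le C$, with $C$ independent of $u$. In particular, $F$ is a bijection between the spaces $\cE^p$.

Fix $u,v,\tau$, and put
\[
y=(u+\tau)\land v,\qquad y'=(Fu+\tau+5C)\land Fv,\qquad w=Fy+2C.
\]
On $\{y'<Fv\}$ we have $y'=Fu+\tau+5C>w$ almost everywhere for $\MA(y')$. On $\{y=v\}$ we have $w\ge y'$. The comparison principle gives
\[
\MA(y')(\{y'<Fv\})\le\MA(y')(\{w<y'\})\le\MA(w)(\{w<y'\})\le\MA(y)(\{y<v\}).
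\]
By Lemma~\ref{lem:sigma}(1), $\sigma_{Fu,Fv}((\tau+5C,\infty))\le\sigma_{u,v}([\tau,\infty))$. The same holds with the two surfaces exchanged. So the quantile functions of the two measures differ by at most $5C$. Lemma~\ref{lem:sigma}(2) now gives $|d_p(Fu,Fv)-d_p(u,v)|\le5C$. \qed

\end{document}
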